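\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ns}{\mathcal{N}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\As}{\mathcal{A}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Weak type $(1,1)$ for Schur multipliers]{Weak type $(1,1)$ for\\ H\"ormander--Mikhlin--Schur multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}
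\maketitle

\begin{abstract}
Let $T_M$ be the Schur multiplier whose symbol is a function $M$ on $\R^n\times\R^n$. We prove that $T_M$ maps the trace class into the weak trace class whenever $M$ satisfies the H\"ormander--Mikhlin--Schur condition. A Sobolev condition of order larger than $n/2$ in one variable and a H\"older condition in the other are enough. The result holds in every semifinite von Neumann algebra and extends to doubling metric spaces. The proof uses atoms whose cancellation is matched to a generator constructed from $M$. We also obtain the weak type $(1,1)$ of the imaginary powers associated with any symmetric Markov semigroup on a semifinite von Neumann algebra.
\end{abstract}

\section{Introduction}

Let $M$ be a bounded function on $\R^n\times\R^n$. The Schur multiplier $T_M$ sends the Hilbert--Schmidt operator on $L^2(\R^n)$ with kernel $f(x,y)$ to the one with kernel $M(x,y)f(x,y)$. Conde-Alonso, Gonz\'alez-P\'erez, Parcet and Tablate~\cite{CGPT} proved that if
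\begin{equation}\label{HMS}
|\partial_x^\gamma M(x,y)|+|\partial_y^\gamma M(x,y)|\leq K|x-y|^{-|\gamma|},\qquad |\gamma|\leq [n/2]+1,
\end{equation}
then $T_M$ is bounded on the Schatten class $S_p$ for every $1<p<\infty$, with norm $O(p^2/(p-1))$. Condition~\eqref{HMS} is called the \emph{H\"ormander--Mikhlin--Schur condition}. In this paper we prove the corresponding endpoint estimate at $p=1$, namely that $T_M$ is bounded from $S_1$ to $S_{1,\infty}$.

\smallskip

This estimate has a long history for particular symbols. For $M(x,y)=\operatorname{sgn}(x-y)$ it is Macaev's theorem on the triangular truncation~\cite{GK}. For regular Toeplitz symbols $M(x,y)=m(x-y)$ it follows by transference from the operator-valued Calder\'on--Zygmund theory of Parcet~\cite{Parcet}; see also~\cite{CCP}. For the divided differences of a Lipschitz function it is the content of the Nazarov--Peller conjecture, which Caspers, Potapov, Sukochev and Zanin~\cite{CPSZ} settled by a reduction to the Toeplitz case; see~\cite{CSZ} for several variables.

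For a general symbol, the argument of~\cite{CGPT} leads to singular integrals whose kernels do not commute with the functions they act on, and it provides an endpoint of $BMO$ type. The later approach through Riesz--Schur transforms~\cite{GPPR} concerns the range $1<p<\infty$. To the best of our knowledge, the weak type $(1,1)$ under~\eqref{HMS} has remained open, even for $n=1$.

\smallskip

We work with double operator integrals in an arbitrary semifinite von Neumann algebra. This includes Schur multipliers on $L^2(\R^n)$, their discrete versions, and their matrix amplifications. We prove that
\begin{itemize}
\item \emph{$T_M$ is of weak type $(1,1)$ if $M$ satisfies a scale-invariant Sobolev condition of order $\sigma>n/2$ in one variable and a H\"older condition of any positive order in the other. In particular, this holds under~\eqref{HMS}};
\item \emph{on any complete doubling metric space, $T_M$ is of weak type $(1,1)$ if, away from the diagonal, $M$ is locally the scalar product of two H\"older maps, uniformly at all scales}.
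\end{itemize}
The precise statements are Theorems~\ref{thm:euclid} and~\ref{thm:metric}. The H\"older condition in the second variable cannot be omitted (Remark~\ref{rem:sharp}).

\smallskip

Our starting point is an idea from Bruno's work on the inverse Gauss measure~\cite{Bruno}, which builds on that of Mauceri, Meda and Vallarino~\cite{MMVAtomic,MMV}. There, an atom $a$ is required to be orthogonal to the quasi-harmonic functions of an operator $L$. This forces the potential $u=L^{-1}a$ to be supported in the same ball as $a$. One can then write $Ta=(TL)u$, and use only the off-diagonal part of $TL$ outside the ball. A main lesson of~\cite{Bruno} is that the cancellation has to match the singular integral: a translation of $L$ can turn a bounded operator into an unbounded one.

A Schur multiplier does not come with an operator $L$, so we construct one from the symbol. We show that, on every finite set, a real symbol as above can be written as
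\begin{equation}\label{quotient}
M(x,y)=\frac{\langle Uc(x),c(y)\rangle}{\|c(x)-c(y)\|^2},\qquad x\neq y,
\end{equation}
where $c$ takes values in a Hilbert space and the norm of the operator $U$ is under control (Proposition~\ref{prop:rep}). If $L$ is the Schur multiplier with symbol $\|c(x)-c(y)\|^2$, then~\eqref{quotient} implies that $T_ML$ is dominated by $L$ outside the support of the potential. Since $c$ appears on both sides of~\eqref{quotient}, we find it by an iteration in the manner of Rubio de Francia~\cite{RdF}. Formula~\eqref{quotient} is reminiscent of the L\'evy multipliers of Ba\~nuelos and Bogdan~\cite{BB}. The idea of relating H\"ormander--Mikhlin multipliers to Riesz transforms of fractional order is due to Junge, Mei and Parcet~\cite{JMP}, and was developed for Schur multipliers in~\cite{GPPR}.

It remains to split an integrable operator into a bounded part and an atom. For functions, this can be done by solving an obstacle problem~\cite{BS}. Ouyang, Spector and Stockdale~\cite{OSS} used such a decomposition to obtain a dimension-free weak type estimate for the Riesz transform, and Chen, Jiang, Li and Li~\cite{CJLL} extended it to sub-Markovian semigroups and to all complete manifolds; see also~\cite{BSapp,LLL}. We borrow this scheme, and prove the noncommutative version that we need.

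\smallskip

The same atoms apply when a generator is given in advance. We prove that
\begin{itemize}
\item \emph{if $-\As$ generates a symmetric Markov semigroup on a semifinite von Neumann algebra, then $m(\As)$ is of weak type $(1,1)$ for every $m$ which is bounded and holomorphic in a sector of half-angle larger than $\pi/2$. In particular, this holds for the imaginary powers of $\As$}.
\end{itemize}
This is Theorem~\ref{thm:markov}. It supplies an endpoint at $p=1$ for the functional calculus studied by Junge, Le Merdy and Xu~\cite{JLX}; for $BMO$ estimates see Junge and Mei~\cite{JM}.

\subsection*{Structure of the paper and notation}
Section~\ref{sec:prel} recalls singular numbers and double operator integrals. In Section~\ref{sec:atoms} we introduce the atoms and prove a criterion for the weak type $(1,1)$. Section~\ref{sec:quot} applies it to symbols of the form~\eqref{quotient}. The main theorems are proved in Section~\ref{sec:schur}, and Markov semigroups are treated in Section~\ref{sec:markov}.

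Throughout, $\Ns$ is a von Neumann algebra with a normal semifinite faithful trace $\tau$, and $L^p=L^p(\Ns,\tau)$. If $e$ is a projection, we put $e^\perp=1-e$. Balls are closed, and the support of a map on a finite set is the set where it does not vanish. The letter $C$ denotes a constant which may change from line to line. It never depends on $\Ns$ or on the cardinality of a finite set.

\section{Preliminaries}\label{sec:prel}

The singular numbers of a $\tau$-measurable operator $f$ are
\[
\mu_t(f)=\inf\{\|fe\|_\infty\colon e \text{ a projection in } \Ns,\ \tau(e^\perp)\leq t\},\qquad t>0,
\]
and $\|f\|_{1,\infty}=\sup_{t>0}t\mu_t(f)$. We shall use the following facts from~\cite{FK}. First,
\begin{equation}\label{mu}
\mu_{s+t}(f+g)\leq\mu_s(f)+\mu_t(g),\qquad \mu_t(f)\leq t^{-1/p}\|f\|_p,
\end{equation}
and $\mu_t(ef)=\mu_t(fe)=0$ if $e$ is a projection with $\tau(e)\leq t$. Second,
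\begin{equation}\label{fatou}
\|f\|_{1,\infty}\leq\liminf_k\|f_k\|_{1,\infty}\qquad\text{if } f_k\to f \text{ in } L^2.
\end{equation}
A bounded operator $T$ on $L^2$ is \emph{of weak type $(1,1)$ with constant $C$} if $\|Tf\|_{1,\infty}\leq C\|f\|_1$ for all $f\in L^1\cap L^2$.

\begin{lemma}\label{lem:lip}
Let $\lambda>0$, let $y\in L^2$ be self-adjoint, and put $u=(y-\lambda)_+$. Then $u\in L^1\cap L^2$, and its support projection has finite trace. The map $y\mapsto u$ is $1$-Lipschitz for the $L^2$ norm.
\end{lemma}

\begin{proof}
The support of $u$ is $1_{(\lambda,\infty)}(y)$, whose trace is at most $\lambda^{-2}\|y\|_2^2$. This gives the first assertion. Put $v=y-u$, so that $v\leq\lambda$ and $vu=\lambda u$. If $u',v'$ correspond to a second element $y'$, then
\[
\tau\big((v-v')(u-u')\big)=\tau\big((\lambda-v')u\big)+\tau\big((\lambda-v)u'\big)\geq0.
\]
Hence $\|u-u'\|_2^2\leq\tau((y-y')(u-u'))\leq\|y-y'\|_2\|u-u'\|_2$.
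\end{proof}

\subsection{Double operator integrals}
Let $(X,d)$ be a complete separable metric space, and let $E$ be a Borel spectral measure on $X$ with values in $\Ns$. Left and right multiplication by $E$ are commuting spectral measures on $L^2$, and their product is a spectral measure on $X\times X$~\cite{BirSol}. The integral of a bounded Borel function $M$ against this product is denoted by $T_M$, and $\|T_M\|_{2\to2}\leq\sup|M|$.

If $\Ns=B(L^2(\R^n))$ and $E(S)$ is multiplication by $1_S$, then $T_M$ is the Schur multiplier of the introduction. If $X$ is finite and $E_x=E(\{x\})$, then
\[
T_Mf=\sum_{x,y\in X}M(x,y)E_xfE_y.
\]

\emph{We shall always assume that $M$ vanishes on the diagonal.} Nothing is lost in this way. Indeed, the multiplier whose symbol is the indicator of the diagonal is a strong limit of block-diagonal projections, so it is contractive for the $L^1$ norm. The values of $M$ on the diagonal therefore contribute an operator which is bounded for that norm.

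\begin{lemma}\label{lem:finite}
Let $M$ be bounded and continuous off the diagonal. Suppose that $T_M$ is of weak type $(1,1)$ with constant $C$ for all finitely supported spectral measures. Then the same holds for every spectral measure $E$.
\end{lemma}

\begin{proof}
Let $(z_k)$ be dense in $X$, and let $\pi_k(x)$ be the first point of $\{z_1,\dots,z_k\}$ which is nearest to $x$. The symbols $M_k(x,y)=M(\pi_k(x),\pi_k(y))$ are uniformly bounded and converge to $M$ at every point. Thus $T_{M_k}f\to T_Mf$ in $L^2$. Now $T_{M_k}$ is the operator defined by $M$ and by the image of $E$ under $\pi_k$, so the conclusion follows from~\eqref{fatou}.
\end{proof}

\section{Atoms adapted to a generator}\label{sec:atoms}

\begin{definition}\label{def:adm}
Let $L$ be a bounded, self-adjoint and nonnegative operator on $L^2$ such that $L(f^*)=(Lf)^*$ for all $f$. We call $L$ an \emph{admissible generator} if, for every positive $u\in L^2$ whose support $e$ has finite trace,
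\begin{itemize}
\item[(i)] $Lu\in L^1$ and $\tau(Lu)\geq0$;
\item[(ii)] $e^\perp(Lu)e^\perp\leq0$.
\end{itemize}
In this case we say that $Lu$ is an \emph{$L$-atom} with \emph{potential} $u$ and \emph{base} $e$.
\end{definition}

An $L$-atom with base $e$ is orthogonal to every $h\in L^2$ which is harmonic on $e$, in the sense that $e(Lh)e=0$. As in~\cite{Bruno}, what we use is that its potential is supported in $e$. Since $L$ is not local, the atom itself has a tail outside $e$, and (ii) says that this tail has a sign.

The aim of this section is the following criterion.

\begin{theorem}\label{thm:criterion}
Let $L$ be an admissible generator, and let $T$ be a bounded operator on $L^2$ which vanishes on $\ker L$. Suppose that, for every $L$-atom $a$ with base $e$,
\begin{equation}\label{domination}
\|e^\perp(Ta)e^\perp\|_1\leq B\,\|e^\perp ae^\perp\|_1.
\end{equation}
Then $T$ is of weak type $(1,1)$ with constant $32(\|T\|_{2\to2}+B)$.
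\end{theorem}

We first prove a noncommutative version of the obstacle decomposition of~\cite{OSS,CJLL}.

\begin{proposition}\label{prop:dec}
Let $L$ be an admissible generator, let $f\in L^1\cap L^2$ be positive, and let $\lambda,\eps>0$. There exist $g\in L^1\cap L^2$ and an $L$-atom $Lu$, with potential $u$ and base $e$, such that
\[
f=g+(L+\eps)u,\qquad 0\leq g\leq\lambda,
\]
and each of the numbers $\tau(g)$, $\lambda\tau(e)$ and $\|e^\perp(Lu)e^\perp\|_1$ is at most $\tau(f)$.
\end{proposition}

\begin{proof}
Choose $h>0$ with $h(\|L\|+\eps)\leq1$. Then $1-h(L+\eps)$ has norm at most $1-h\eps$ on $L^2$. By Lemma~\ref{lem:lip}, the map
\[
u\longmapsto\big(u+hf-h(L+\eps)u-h\lambda\big)_+
\]
is a strict contraction of the self-adjoint part of $L^2$. Let $u$ be its fixed point, and put
\[
g=f-(L+\eps)u,\qquad y=u+hg.
\]
Then $u=(y-h\lambda)_+$ and $hg=\min(y,h\lambda)$. Therefore $u$ is positive, and its support $e$ has finite trace. Moreover $g\leq\lambda$, $g$ commutes with $e$, and $ge=\lambda e$. Since $e^\perp u=0$,
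\begin{equation}\label{gsplit}
g=\lambda e+e^\perp ge^\perp=\lambda e+e^\perp fe^\perp+\big({-e^\perp(Lu)e^\perp}\big).
\end{equation}
By Definition~\ref{def:adm}, (ii), all three terms on the right are positive. By (i), we have $g\in L^1$ and $\tau(g)\leq\tau(f)$. The remaining bounds follow by taking traces in~\eqref{gsplit}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:criterion}}
For $\eps>0$ put $T_\eps=TL(L+\eps)^{-1}$. Then $\|T_\eps\|_{2\to2}\leq\|T\|_{2\to2}$. Since $T$ vanishes on $\ker L$, the spectral theorem shows that $T_\eps\to T$ strongly as $\eps\to0$.

Let $f\in L^1\cap L^2$ be positive and nonzero, and let $t>0$. Apply Proposition~\ref{prop:dec} with $\lambda=\tau(f)/t$, and put $Y=TLu$. Then
\[
T_\eps f=T_\eps g+Y=T_\eps g+e^\perp Ye^\perp+eY+e^\perp Ye.
\]
Since $\tau(e)\leq t$, the singular number $\mu_t$ of each of the last two terms is zero. Since $\|g\|_2^2\leq\lambda\tau(g)\leq\tau(f)^2/t$, we obtain from~\eqref{mu} and~\eqref{domination}
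\[
\mu_{4t}(T_\eps f)\leq t^{-1/2}\|T_\eps g\|_2+t^{-1}\|e^\perp Ye^\perp\|_1\leq t^{-1}(\|T\|_{2\to2}+B)\,\tau(f).
\]
By~\eqref{fatou}, it follows that $\|Tf\|_{1,\infty}\leq4(\|T\|_{2\to2}+B)\|f\|_1$.

A general $f\in L^1\cap L^2$ has the form $f_1-f_2+i(f_3-f_4)$, with $f_k$ positive and $\sum_k\|f_k\|_1\leq2\|f\|_1$. The inequality $\mu_{4t}(Tf)\leq\sum_k\mu_t(Tf_k)$ completes the proof.\qed

\section{Quotient symbols}\label{sec:quot}

In this section we prove an estimate which involves no geometry and no dimension.

\begin{theorem}\label{thm:quot}
Let $X$ be a finite set, $c$ an injective map from $X$ to a real Hilbert space $\Hs$, and $U$ a bounded operator on $\Hs$. Suppose that, for some functions $F,G\colon X\to\C$,
\begin{equation}\label{quot}
M(x,y)\,\|c(x)-c(y)\|^2=\langle Uc(x),c(y)\rangle+F(x)+G(y)\qquad\forall\, x,y\in X.
\end{equation}
Then $T_M$ is of weak type $(1,1)$ with constant $32(\sup|M|+\|U\|/2)$.
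\end{theorem}

\begin{proof}
Replacing $\Hs$ by the span of $c(X)$, and $U$ by its compression, we may assume that $\Hs$ has finite dimension. By the singular value decomposition, there are orthonormal bases $(v_i)$, $(w_i)$ and numbers $0\leq s_i\leq\|U\|$ such that
\[
\langle Uc(x),c(y)\rangle=\sum_is_i\langle c(x),v_i\rangle\langle c(y),w_i\rangle.
\]
Consider the self-adjoint elements of $\Ns$
\[
V_i=\sum_x\langle c(x),v_i\rangle E_x,\qquad W_i=\sum_x\langle c(x),w_i\rangle E_x.
\]

Let $L$ be the multiplier with symbol $\|c(x)-c(y)\|^2$. It is bounded on $L^1$ and on $L^2$, it is self-adjoint and nonnegative on $L^2$, and it commutes with the involution. Expanding the symbol in either basis gives
\[
Lu=\sum_i\big(V_i^2u+uV_i^2-2V_iuV_i\big)=\sum_i\big(W_i^2u+uW_i^2-2W_iuW_i\big).
\]
Let $u\in L^2$ be positive, with support $e$ of finite trace. Then $\tau(Lu)=0$, and
\begin{equation}\label{tail}
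-e^\perp(Lu)e^\perp=2\sum_ie^\perp V_iuV_ie^\perp=2\sum_ie^\perp W_iuW_ie^\perp\geq0.
\end{equation}
Thus $L$ is admissible. Since $c$ is injective, $\ker L$ consists of the block-diagonal elements, on which $T_M$ vanishes.

The operator $T_ML$ has symbol~\eqref{quot}. The terms $F(x)$ and $G(y)$ multiply $u$ on one side only, so they disappear after compression by $e^\perp$. Hence
\[
e^\perp(T_MLu)e^\perp=\sum_is_i\,e^\perp V_iuW_ie^\perp.
\]
By H\"older's inequality and~\eqref{tail},
\begin{align*}
\|e^\perp(T_MLu)e^\perp\|_1&\leq\frac{\|U\|}{2}\sum_i\Big(\|u^{1/2}V_ie^\perp\|_2^2+\|u^{1/2}W_ie^\perp\|_2^2\Big)\\
&=\frac{\|U\|}{2}\,\|e^\perp(Lu)e^\perp\|_1.
\end{align*}
The conclusion follows from Theorem~\ref{thm:criterion}.
\end{proof}

The case $U=0$ already has the following consequence, in which the constant does not depend on $n$ or $\gamma$.

\begin{corollary}\label{cor:holder}
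Let $0<\gamma\leq1$, and let $\varphi\colon\R^n\to\C$ satisfy $|\varphi(x)-\varphi(y)|\leq|x-y|^\gamma$. Then the multiplier with symbol $(\varphi(x)-\varphi(y))/|x-y|^\gamma$ is of weak type $(1,1)$ with constant $32$.
\end{corollary}

\begin{proof}
By Schoenberg's theorem~\cite{Sch}, there is a map $c$ from $\R^n$ to a Hilbert space such that $\|c(x)-c(y)\|^2=|x-y|^\gamma$. Apply Theorem~\ref{thm:quot} with $U=0$ and $F=-G=\varphi$, and then Lemma~\ref{lem:finite}.
\end{proof}

\section{Weak type $(1,1)$ for Schur multipliers}\label{sec:schur}

We now state the main results. Fix $\eta\in C_c^\infty(\R^n\setminus\{0\})$ which equals $1$ on $\{1/4\leq|\xi|\leq2\}$, and denote by $H^\sigma$ the $L^2$-Sobolev space of order $\sigma$ on $\R^n$.

\begin{theorem}\label{thm:euclid}
Let $\sigma>n/2$ and $0<\delta\leq1$. Let $M$ be continuous off the diagonal of $\R^n\times\R^n$, and suppose that
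\begin{itemize}
\item[\emph{(i)}] $\|\eta(\cdot)\,M(y+t\,\cdot\,,y)\|_{H^\sigma}\leq K$ for all $y\in\R^n$ and $t>0$;
\item[\emph{(ii)}] $|M(x,y)-M(x,y')|\leq K\big(|y-y'|/|x-y|\big)^\delta$ whenever $0<|y-y'|\leq|x-y|/2$.
\end{itemize}
Then, for every $\Ns$ and every spectral measure on $\R^n$ with values in $\Ns$,
\[
\|T_Mf\|_{1,\infty}\leq CK\|f\|_1\qquad\forall\, f\in L^1\cap L^2,
\]
where $C$ depends only on $n$, $\sigma$, $\delta$ and $\eta$.
\end{theorem}

Condition~\eqref{HMS} implies (i) and (ii) with $\sigma=[n/2]+1$, $\delta=1$, and a constant comparable to $K$.

Theorem~\ref{thm:euclid} is a particular case of a result on metric spaces. We say that $(X,d)$ is \emph{doubling with constant $D$} if every ball of radius $2r$ contains at most $D$ points whose mutual distances are at least $r$. Given $0<\beta\leq1$, $r>0$, and a map $a$ from a subset of $X$ to a Hilbert space, put
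\[
\|a\|_{(r)}=\sup_x\|a(x)\|+r^\beta\sup_{x\neq x'}\frac{\|a(x)-a(x')\|}{d(x,x')^\beta}.
\]
This quantity increases with $r$, and $\|a\otimes b\|_{(r)}\leq\|a\|_{(r)}\|b\|_{(r)}$.

\begin{definition}\label{def:fact}
A symbol $M$ has a \emph{local factorization} of order $\beta$ and constant $K$ if the following holds. For all $x_0\neq y_0$, with $r=d(x_0,y_0)$, there are maps $a$ on $B(x_0,r/4)$ and $b$ on $B(y_0,r/4)$, with values in the same Hilbert space, such that
\[
M(x,y)=\langle a(x),b(y)\rangle\ \text{ on } B(x_0,r/4)\times B(y_0,r/4),\qquad\|a\|_{(r)}\|b\|_{(r)}\leq K.
\]
\end{definition}

\begin{theorem}\label{thm:metric}
Let $X$ be a complete metric space which is doubling with constant $D$, and let $M$ have a local factorization of order $\beta$ and constant $K$. Then $T_M$ is of weak type $(1,1)$ with constant $CK$, where $C$ depends only on $D$ and $\beta$.
\end{theorem}

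\subsection{A Whitney decomposition of the symbol}\label{subsec:whitney}
In this subsection and in the next one, $X$ is finite and doubling with constant $D$. The symbol $M$ is real, and it has a local factorization of order $\beta$ and constant $1$ through real Hilbert spaces. All constants depend only on $D$ and $\beta$.

\begin{lemma}\label{lem:whitney}
There is a finite set $W$, and for each $w\in W$ a number $r_w\in2^{\Z}$, a ball $B_w=B(z_w,38r_w)$, and maps $a_w,b_w$ from $X$ to a real Hilbert space, with the following properties.
\begin{itemize}
\item[\emph{(1)}] $M(x,y)=\sum_w\langle a_w(x),b_w(y)\rangle$ for all $x,y\in X$.
\item[\emph{(2)}] The maps $a_w,b_w$ are supported in $B_w$, and $\|a_w\|_{(r_w)}+\|b_w\|_{(r_w)}\leq C$.
\item[\emph{(3)}] If $x\in\supp a_w$ and $y\in\supp b_w$, then $d(x,y)>8r_w$.
\item[\emph{(4)}] For each $x$ and $r$, there are at most $C$ indices $w$ with $r_w=r$ and $x\in B_w$.
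\item[\emph{(5)}] There are real functions $\phi_w$, supported in $B_w$ and with $\|\phi_w\|_{(r_w)}\leq C$, which separate the points of $X$.
\end{itemize}
\end{lemma}

\begin{proof}
For $j\in\Z$, let $N_j$ be a maximal $2^j$-separated subset of $X$. Dividing the functions $(2-2^{-j}d(\cdot,z))_+$, $z\in N_j$, by their sum, we obtain a partition of unity $(\theta^j_z)_{z\in N_j}$. The function $\theta^j_z$ is supported in $B(z,2^{j+1})$, and its Lipschitz constant is at most $C2^{-j}$. Define
\[
\Theta_j(x,y)=\sum_{z,z'\in N_j,\ d(z,z')\leq12\cdot2^j}\theta^j_z(x)\,\theta^j_{z'}(y).
\]
Then $\Theta_j(x,y)=1$ if $d(x,y)\leq8\cdot2^j$, and $\Theta_j(x,y)=0$ if $d(x,y)>16\cdot2^j$. Hence $\sum_j(\Theta_{j+1}-\Theta_j)$ equals $1$ off the diagonal and $0$ on it.

For $w=(j,z,z',\zeta,\zeta')$, with $z,z'\in N_j$ and $\zeta,\zeta'\in N_{j+1}$, put
\[
\phi_w=\theta^j_z\theta^{j+1}_\zeta,\qquad\phi'_w=\theta^j_{z'}\theta^{j+1}_{\zeta'},\qquad r_w=2^j,\qquad z_w=z.
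\]
We keep only those $w$ for which neither $\phi_w$ nor $\phi'_w$ is identically zero. For these, $d(z,\zeta)$ and $d(z',\zeta')$ are at most $6r_w$. In particular, $d(z,z')\leq12r_w$ implies $d(\zeta,\zeta')\leq24r_w$.

Let $W$ consist of those $w$ for which $d(z,z')>12r_w$ and $d(\zeta,\zeta')\leq24r_w$. Expanding $\Theta_{j+1}$ and $\Theta_j$ in both partitions of unity and subtracting, we get
\begin{equation}\label{partition}
1_{\{x\neq y\}}=\sum_{w\in W}\phi_w(x)\phi'_w(y).
\end{equation}
For $w\in W$ we have $12r_w<d(z,z')\leq36r_w$. Thus $W$ is finite. The supports of $\phi_w$ and $\phi'_w$ lie in $B_w$, at distance larger than $8r_w$ from each other. Together with~\eqref{partition}, this proves (5). Property (4) follows from the doubling condition.

Finally, apply Definition~\ref{def:fact} to the pair $(z,z')$, and rescale the resulting maps $a,b$ so that both have norm at most $1$. Their domains contain the supports of $\phi_w$ and $\phi'_w$, respectively. The maps $a_w=\phi_wa$ and $b_w=\phi'_wb$, extended by zero, satisfy (1), (2) and (3).
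\end{proof}

\subsection{Construction of the generator}
Fix $\alpha=3\beta/2$. We shall use both of the inequalities $\beta<\alpha<2\beta$.

A \emph{system} is a family $(c_w)_{w\in W}$ of maps from $X$ to real Hilbert spaces, such that $c_w$ is supported in $B_w$ and $\|c_w\|_{(r_w)}\leq1$. We identify a system with the map
\[
c(x)=\bigoplus_{w\in W}r_w^{\alpha/2}c_w(x),
\]
and we write $\psi_c(x,y)=\|c(x)-c(y)\|^2$. The next lemma shows that the product $M\psi_c$ can be expressed through another system, with a bound that does not depend on $c$.

\begin{lemma}\label{lem:step}
For every system $c$, there exist a system $c'$ and an operator $U$, with $\|U\|\leq C$, such that
\[
M(x,y)\,\psi_c(x,y)=\langle Uc'(x),c'(y)\rangle\qquad\forall\, x,y\in X.
\]
\end{lemma}

\begin{proof}
Fix $w\in W$ and write $r=r_w$. We separate the small scales from the large ones by setting
\[
h(x)=\sum_{v\colon r_v\leq r/16}\Big(\frac{r_v}{r}\Big)^\alpha\|c_v(x)\|^2,\qquad
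k(x)=\bigoplus_{v\colon r_v>r/16}\Big(\frac{r_v}{r}\Big)^{\alpha/2}\big(c_v(x)-c_v(z_w)\big).
\]
Let $x\in\supp a_w$ and $y\in\supp b_w$. If $r_v\leq r/16$, then the diameter of $B_v$ is smaller than $8r$, so at least one of $c_v(x)$ and $c_v(y)$ vanishes by Lemma~\ref{lem:whitney}, (3). Therefore
\begin{equation}\label{psisplit}
r^{-\alpha}\psi_c(x,y)=h(x)+h(y)+\|k(x)-k(y)\|^2=\langle\xi_w(x),\omega_w(y)\rangle,
\end{equation}
where
\[
\xi_w=\big(h+\|k\|^2,\ 1,\ \sqrt2\,k\big),\qquad\omega_w=\big(1,\ h+\|k\|^2,\ -\sqrt2\,k\big).
\]

We claim that the restrictions of $\xi_w$ and $\omega_w$ to $B_w$ have $\|\cdot\|_{(r)}$-norm at most $C$. Let $x,x'\in X$ and $s=d(x,x')$. By Lemma~\ref{lem:whitney}, (4), at each scale only boundedly many of the $c_v$ are nonzero at $x$ or at $x'$. Hence $h\leq C$. Moreover, with $\rho$ ranging over $2^{\Z}$,
\[
|h(x)-h(x')|\leq C\sum_{\rho\leq r/16}\Big(\frac\rho r\Big)^\alpha\Big(\frac s\rho\Big)^\beta\leq C\Big(\frac sr\Big)^\beta,
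\]
because $\alpha>\beta$, and
\[
\|k(x)-k(x')\|^2\leq C\sum_{\rho>r/16}\Big(\frac\rho r\Big)^\alpha\Big(\frac s\rho\Big)^{2\beta}\leq C\Big(\frac sr\Big)^{2\beta},
\]
because $\alpha<2\beta$. Since $k(z_w)=0$, the last estimate also shows that $\|k\|\leq C$ on $B_w$. The claim follows.

The maps $a_w\otimes\xi_w$ and $b_w\otimes\omega_w$ are supported in $B_w$, and their $\|\cdot\|_{(r)}$-norms on $X$ are at most $C$. For pairs of points in $B_w$ this follows from the claim. If $x\in B_w$ and $x'\notin B_w$, we use $\|a_w(x)\|=\|a_w(x)-a_w(x')\|$, and the same identity for $b_w$. Thus, for a suitable constant $C_1$,
\[
c'_w=C_1^{-1}\big(a_w\otimes\xi_w,\ b_w\otimes\omega_w\big)
\]
defines a system. Let $U$ act on the summand of index $w$ by $(v_1,v_2)\mapsto C_1^2(0,v_1)$. Then $\|U\|\leq C_1^2$. By~\eqref{psisplit} and Lemma~\ref{lem:whitney}, (1),
\[
\langle Uc'(x),c'(y)\rangle=\sum_wr_w^\alpha\langle a_w(x),b_w(y)\rangle\langle\xi_w(x),\omega_w(y)\rangle=M(x,y)\,\psi_c(x,y).\qedhere
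\]
\end{proof}

\begin{proposition}\label{prop:rep}
There exist an injective map $c$ from $X$ to a real Hilbert space and an operator $U$, with $\|U\|\leq C$, such that
\[
M(x,y)\,\|c(x)-c(y)\|^2=\langle Uc(x),c(y)\rangle\qquad\forall\, x,y\in X.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:whitney}, (5), a constant multiple of $(\phi_w)$ is a system $c^0$ which is injective as a map on $X$. Repeated use of Lemma~\ref{lem:step} gives systems $c^1,c^2,\dots$ and operators $U_1,U_2,\dots$ such that
\[
M(x,y)\,\psi_{c^{j-1}}(x,y)=\langle U_jc^j(x),c^j(y)\rangle,\qquad\|U_j\|\leq C.
\]
Put $U_0=0$ and
\[
c=\bigoplus_{j\geq0}2^{-j/2}c^j,\qquad U=\bigoplus_{j\geq0}2U_j.
\]
The first sum converges, since $\|c^j(x)\|^2\leq\sum_wr_w^\alpha$ for every $j$. The map $c$ is injective, $\|U\|\leq2C$, and
\[
M(x,y)\,\|c(x)-c(y)\|^2=\sum_{j\geq1}2^{-(j-1)}\langle U_jc^j(x),c^j(y)\rangle=\langle Uc(x),c(y)\rangle.\qedhere
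\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:metric}}
We may assume that $K=1$. The real and imaginary parts of $M$ have local factorizations through the underlying real Hilbert spaces, so by~\eqref{mu} we may also assume that $M$ is real. The local factorization implies that $|M|\leq1$ and that $M$ is continuous off the diagonal.

A doubling space is separable. Both the doubling condition and the local factorization pass to subsets, with the same constants. By Lemma~\ref{lem:finite}, it is therefore enough to consider a finite space $X$. In this case the result follows from Proposition~\ref{prop:rep} and Theorem~\ref{thm:quot}.\qed

\subsection{Proof of Theorem~\ref{thm:euclid}}
Choose $s$ such that $n/2<s<\min(\sigma,n/2+1)$, and put
\[
\beta=\min\big(s-n/2,\ \delta(1-s/\sigma)\big).
\]
By Theorem~\ref{thm:metric}, it suffices to show that $M$ has a local factorization of order $\beta$ and constant $CK$. The hypotheses are invariant under dilations, so we may assume that $|x_0-y_0|=1$.

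Let $\chi$ be a smooth function, supported in $B(x_0,1/2)$ and equal to $1$ on $B(x_0,1/4)$, obtained by translating a fixed function. For $y\in B(y_0,1/4)$ put $a(y)=\chi\,M(\cdot,y)$. On the support of $\chi$ we have $1/4\leq|x-y|\leq7/4$, so (i) gives
\[
\|a(y)\|_{H^\sigma}\leq CK.
\]
Moreover, for $y,y'\in B(y_0,1/4)$,
\[
\|a(y)-a(y')\|_{L^2(\R^n)}\leq CK|y-y'|^\delta.
\]
This follows from (ii) if $|y-y'|\leq1/8$, and from the previous bound otherwise. Interpolating between the two estimates, we get
\[
\|a(y)-a(y')\|_{H^s}\leq CK|y-y'|^{\delta(1-s/\sigma)}.
\]

Since $s>n/2$, evaluation at a point $x$ is given by the scalar product with a vector $\kappa(x)\in H^s$. The embedding of $H^s$ into the H\"older space of order $s-n/2$ shows that
\[
\|\kappa(x)\|_{H^s}\leq C,\qquad\|\kappa(x)-\kappa(x')\|_{H^s}\leq C|x-x'|^{s-n/2}.
\]
On $B(x_0,1/4)\times B(y_0,1/4)$ we have $M(x,y)=\langle\kappa(x),\overline{a(y)}\rangle_{H^s}$. This is the required factorization.\qed

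\begin{remark}
The adjoint of $T_M$ is $T_{\overline M}$. Hence, by the Marcinkiewicz interpolation theorem and duality, the symbols in Theorems~\ref{thm:euclid} and~\ref{thm:metric} satisfy $\|T_M\|_{p\to p}\leq CKp^2/(p-1)$ for $1<p<\infty$. This recovers the bound of~\cite{CGPT} under~\eqref{HMS}. The divided differences of a Lipschitz function on $\R$ satisfy (i) and (ii) with $\sigma=\delta=1$, so the weak type estimate of~\cite{CPSZ} for these symbols is also a particular case.
\end{remark}

\begin{remark}\label{rem:sharp}
Condition (ii) of Theorem~\ref{thm:euclid} cannot be dropped. Let $n=1$, and let $(m_{jk})$ be any $N\times N$ matrix with $|m_{jk}|\leq1$. Take $\phi\in C_c^\infty((1/2,2))$ with $\phi(1)=1$. Take also continuous functions $0\leq\theta_k\leq1$ with disjoint supports in $(0,1/4)$, and points $y_k$ with $\theta_k(y_k)=1$. The symbol
\[
M(x,y)=\sum_{j,k=1}^Nm_{jk}\,\phi(4^{-j}x)\,\theta_k(y)
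\]
satisfies (i) for every $\sigma$, uniformly in the matrix, and $M(4^j,y_k)=m_{jk}$. If (i) alone implied the conclusion, then by interpolation all such matrices would be uniformly bounded Schur multipliers on $S_p$ for $1<p<2$. This is false, as one sees by applying a Hadamard matrix to the matrix whose entries all equal $1$.
\end{remark}

\section{Weak type $(1,1)$ for spectral multipliers}\label{sec:markov}

By a \emph{symmetric Markov semigroup} we mean a strongly continuous semigroup $P_t=e^{-t\As}$ of self-adjoint contractions on $L^2$ such that, for every positive $u\in L^1\cap L^2$,
\[
P_tu\geq0\qquad\text{and}\qquad\tau(P_tu)\leq\tau(u).
\]
Complete positivity is not required.

\begin{theorem}\label{thm:markov}
Let $(e^{-t\As})$ be a symmetric Markov semigroup, and let $\pi/2<\vartheta<\pi$. Let $m$ be bounded and holomorphic in the sector $\{z\neq0\colon|\arg z|<\vartheta\}$, and set $m(0)=0$. Then $m(\As)$ is of weak type $(1,1)$ with constant $C_\vartheta\sup|m|$, where $C_\vartheta$ depends only on $\vartheta$.
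\end{theorem}

For instance, let $\ell\geq0$ be a conditionally negative definite function on a discrete group, vanishing at the identity, such as the word length on a free group. Then, for every $b\in\R$, the Fourier multiplier $\ell^{ib}1_{\{\ell>0\}}$ is of weak type $(1,1)$ on the group von Neumann algebra.

The proof follows the treatment of imaginary powers in~\cite{Bruno}, with $\As^{1/2}$ in the role of the generator. We need the following subordination formula.

\begin{lemma}\label{lem:sub}
There is a function $h$ on $(0,\infty)$ such that $|h(t)|\leq C_\vartheta\sup|m|\,t^{-3/2}$ and
\[
\zeta^{1/2}m(\zeta)=\int_0^\infty(1-e^{-t\zeta})\,h(t)\,\dd t\qquad\forall\,\zeta\geq0.
\]
\end{lemma}

\begin{proof}
Let $\Gamma$ be the union of the rays $\arg z=\pm(\pi/4+\vartheta/2)$, oriented upwards, and put
\[
h(t)=-\frac1{2\pi i}\int_\Gamma z^{1/2}m(z)\,e^{tz}\,\dd z.
\]
The bound on $h$ holds because $\operatorname{Re}z=-c|z|$ on $\Gamma$, with $c=c(\vartheta)>0$. For $\zeta>0$, Fubini's theorem and Cauchy's formula give
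\[
\int_0^\infty(1-e^{-t\zeta})\,h(t)\,\dd t=\frac1{2\pi i}\int_\Gamma\frac{\zeta\,z^{-1/2}m(z)}{\zeta-z}\,\dd z=\zeta^{1/2}m(\zeta).
\]
For $\zeta=0$ both sides of the formula vanish.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:markov}}
For $\delta>0$, the operator $\As_\delta=\delta^{-1}(1-P_\delta)$ also defines a symmetric Markov semigroup, as the exponential series shows. By the spectral theorem, $m(\As_\delta)\to m(\As)$ strongly as $\delta\to0$. In view of~\eqref{fatou}, we may therefore assume that $\As$ is bounded for both the $L^1$ and the $L^2$ norm. Then the integral
\[
Lu=2\sqrt\pi\,\As^{1/2}u=\int_0^\infty(u-P_tu)\,t^{-3/2}\,\dd t
\]
converges in both norms for every $u\in L^1\cap L^2$.

Let $u\in L^2$ be positive, with support $e$ of finite trace. Then $\tau(Lu)\geq0$, and
\[
-e^\perp(Lu)e^\perp=\int_0^\infty e^\perp(P_tu)e^\perp\,t^{-3/2}\,\dd t\geq0.
\]
Thus $L$ is an admissible generator, and $m(\As)$ vanishes on $\ker L=\ker\As$. By Lemma~\ref{lem:sub},
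\[
e^\perp\big(m(\As)Lu\big)e^\perp=-2\sqrt\pi\int_0^\infty e^\perp(P_tu)e^\perp\,h(t)\,\dd t.
\]
Since $e^\perp(P_tu)e^\perp$ is positive, its $L^1$ norm equals its trace. Hence
\begin{align*}
\|e^\perp(m(\As)Lu)e^\perp\|_1&\leq C_\vartheta\sup|m|\int_0^\infty\tau\big(e^\perp(P_tu)e^\perp\big)\,t^{-3/2}\,\dd t\\
&=C_\vartheta\sup|m|\;\|e^\perp(Lu)e^\perp\|_1.
\end{align*}
This is~\eqref{domination}, and Theorem~\ref{thm:criterion} completes the proof.\qed

\begin{thebibliography}{99}

\bibitem{BB}
R.~Ba\~nuelos, K.~Bogdan, \emph{L\'evy processes and Fourier multipliers}, J.\ Funct.\ Anal.\ 250 (2007), 197--213.

\bibitem{BirSol}
M.~Sh.~Birman, M.~Z.~Solomyak, \emph{Double operator integrals in a Hilbert space}, Integral Equations Operator Theory 47 (2003), 131--168.

\bibitem{BS}
H.~Br\'ezis, W.~A.~Strauss, \emph{Semi-linear second-order elliptic equations in $L^1$}, J.\ Math.\ Soc.\ Japan 25 (1973), 565--590.

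\bibitem{BSapp}
\emph{The Br\'ezis--Strauss decomposition and its applications}, preprint, arXiv:2612.06870.

\bibitem{Bruno}
T.~Bruno, \emph{Singular integrals and Hardy type spaces for the inverse Gauss measure}, arXiv preprint (2018); J.\ Geom.\ Anal.\ 31 (2021).

\bibitem{CCP}
L.~Cadilhac, J.~M.~Conde-Alonso, J.~Parcet, \emph{Spectral multipliers in group algebras and noncommutative Calder\'on--Zygmund theory}, J.\ Math.\ Pures Appl.\ 163 (2022), 450--472.

\bibitem{CPSZ}
M.~Caspers, D.~Potapov, F.~Sukochev, D.~Zanin, \emph{Weak type commutator and Lipschitz estimates: resolution of the Nazarov--Peller conjecture}, Amer.\ J.\ Math.\ 141 (2019), 593--610.

\bibitem{CSZ}
M.~Caspers, F.~Sukochev, D.~Zanin, \emph{Weak type operator Lipschitz and commutator estimates for commuting tuples}, Ann.\ Inst.\ Fourier 68 (2018), 1643--1669.

\bibitem{CJLL}
R.~Chen, R.~Jiang, B.~Li, H.-Q.~Li, \emph{The Coulhon--Duong conjecture for the Riesz transform on complete Riemannian manifolds}, arXiv:2609.23503.

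\bibitem{CGPT}
J.~M.~Conde-Alonso, A.~M.~Gonz\'alez-P\'erez, J.~Parcet, E.~Tablate, \emph{Schur multipliers in Schatten--von Neumann classes}, Ann.\ of Math.\ (2) 198 (2023), 1229--1260.

\bibitem{FK}
T.~Fack, H.~Kosaki, \emph{Generalized $s$-numbers of $\tau$-measurable operators}, Pacific J.\ Math.\ 123 (1986), 269--300.

\bibitem{GK}
I.~C.~Gohberg, M.~G.~Kre\u{\i}n, ``Theory and applications of Volterra operators in Hilbert space'', American Mathematical Society, Providence, RI, 1970.

\bibitem{GPPR}
A.~Gonz\'alez-P\'erez, J.~Parcet, J.~P\'erez Garc\'ia, \'E.~Ricard, \emph{Riesz--Schur transforms}, arXiv preprint (2024).

\bibitem{JLX}
M.~Junge, C.~Le Merdy, Q.~Xu, \emph{$H^\infty$ functional calculus and square functions on noncommutative $L^p$-spaces}, Ast\'erisque 305 (2006).

\bibitem{JM}
M.~Junge, T.~Mei, \emph{BMO spaces associated with semigroups of operators}, Math.\ Ann.\ 352 (2012), 691--743.

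\bibitem{JMP}
M.~Junge, T.~Mei, J.~Parcet, \emph{Noncommutative Riesz transforms -- dimension free bounds and Fourier multipliers}, J.\ Eur.\ Math.\ Soc.\ 20 (2018), 529--595.

\bibitem{LLL}
Bo Li, Ji Li, Jinxia Li, \emph{A geometry-independent endpoint estimate for the Littlewood--Paley $g$-function generated by the Poisson semigroup}, arXiv:2610.21847.

\bibitem{MMVAtomic}
G.~Mauceri, S.~Meda, M.~Vallarino, \emph{Atomic decomposition of Hardy type spaces on certain noncompact manifolds}, J.\ Geom.\ Anal.\ 22 (2012), 864--891.

\bibitem{MMV}
G.~Mauceri, S.~Meda, M.~Vallarino, \emph{Sharp endpoint results for imaginary powers and Riesz transforms on certain noncompact manifolds}, Studia Math.\ 224 (2014), 153--168.

\bibitem{OSS}
Y.~Ouyang, D.~Spector, C.~B.~Stockdale, \emph{A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform on $\R^n$}, arXiv:2608.18068.

\bibitem{Parcet}
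J.~Parcet, \emph{Pseudo-localization of singular integrals and noncommutative Calder\'on--Zygmund theory}, J.\ Funct.\ Anal.\ 256 (2009), 509--593.

\bibitem{RdF}
J.~L.~Rubio de Francia, \emph{Factorization theory and $A_p$ weights}, Amer.\ J.\ Math.\ 106 (1984), 533--547.

\bibitem{Sch}
I.~J.~Schoenberg, \emph{Metric spaces and positive definite functions}, Trans.\ Amer.\ Math.\ Soc.\ 44 (1938), 522--536.

\end{thebibliography}

\end{document}
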